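\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,total={160mm,240mm}]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}

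\title{Divisible codes with asymptotically good duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q=p^f$ with $p$ prime, and let $e\ge1$. We prove that there are arbitrarily long $p^e$-divisible linear codes over $\F_q$ whose dimension, minimum distance and dual distance are all linear in the length. The same can be required of any fixed number of their Schur powers. The case $q=2$, $e=3$ answers a question of Reddy and Kashyap.
\end{abstract}

\section{Introduction}

A linear code over $\F_q$ is \textit{$\Delta$-divisible} if $\Delta$ divides the weight of each of its words. Throughout, $q=p^f$ with $p$ prime. The notion is due to Ward, who showed that a divisor prime to $p$ can only come from repeating coordinates, up to scalars and zero coordinates \cite[Theorem 1]{Ward1981}. Powers of $p$ occur for less obvious reasons, for instance in Reed--Muller codes \cite{Ax} and in Griesmer codes \cite{Ward1998,DHX}. Ward's conjecture on the divisor of a Griesmer code was recently proved by Deng and Zhang \cite{DengZhang} and by G.~Zhang \cite{Zhang}. A survey of the subject is given in \cite{Ward2001}.

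The \textit{dual distance} $d^\perp(C)$ of a code $C$ is the minimum distance of $C^\perp$, that is, the least number of linearly dependent coordinates. A sequence of $[n,k,d]_q$ codes with $n\to\infty$ is \textit{asymptotically good} if $k/n$ and $d/n$ are bounded away from zero. Repetition produces asymptotically good $\Delta$-divisible codes for every $\Delta>1$, but they have $d^\perp\le2$. By Ward's theorem this is unavoidable unless $\Delta$ is a power of $p$. It is natural to ask whether a large power of $p$ also forces short dependencies.

The binary Reed--Muller codes that are $2^e$-divisible have dual distance $O(n^{1/e})$. Linear dual distance is attained for $(q,\Delta)=(2,2),(2,4),(3,3),(4,2)$, where divisibility is a quadratic condition and one can count self-dual codes; see \cite{MST,PlessPierce}. We know of no other case in the literature. Reddy and Kashyap \cite[Section V]{RK} posed the first remaining binary case as an open problem: are there asymptotically good $8$-divisible codes with asymptotically good duals?

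By \cite[Section 3.2]{DengZhang}, $p^e$-divisibility amounts to polynomial identities of degree at most $(q-1)p^{e-1}$ among the coordinate forms. This ties the problem to the \textit{Schur powers} $C^{*t}$, which are spanned by the coordinatewise products of $t$ codewords. The closest earlier results are the following.
\begin{itemize}
\item If $q$ is large in terms of $t$, algebraic geometry codes make $C$, $C^\perp$ and $C^{*t}$ asymptotically good; see \cite{Rand2015}. This does not reach the range $t\ge q-1$ that divisibility involves.
\item Over every finite field, $C$ and $C^{*2}$ can both be asymptotically good \cite{Rand2013}. Randriambololona \cite[Appendix C]{Rand2015} asked whether binary codes can do the same for every power, and whether they can do it for the square with $C^\perp$ good as well.
\item San-Jos\'e \cite{SanJose} and Lin, Wu, and Cheng \cite{LWC} constructed asymptotically good quantum codes with transversal $T$ gates, which were the motivation in \cite{RK}. They use concatenation with a fixed inner code, which leaves the dual distance bounded.
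\end{itemize}

We settle the divisibility problem for every field and every divisor. The codes also satisfy both of Randriambololona's requirements, for all powers up to any given order.

\begin{theorem}\label{thm:main}
Let $e,t\ge1$. There is $\delta=\delta(q,e,t)>0$ such that, for every sufficiently large power $n$ of $p$, there is a code $C\le\F_q^n$ for which each of $C,C^{*2},\ldots,C^{*t}$ is $p^e$-divisible and has dimension, minimum distance and dual distance at least $\delta n$.
\end{theorem}

These codes have rate at most $1/2$. Thus asymptotically good $\Delta$-divisible codes over $\F_q$ with asymptotically good duals exist if and only if $\Delta$ is a power of $p$. The puncturing construction of \cite[Section III]{RK} turns the binary ones into asymptotically good quantum codes with a transversal $T$ gate that are \textit{nondegenerate}: every nontrivial stabilizer has linear weight.

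Theorem \ref{thm:main} is deduced from the following result.

\begin{theorem}\label{thm:schur}
Let $t\ge1$ and $0<\epsilon<1$. There is $\delta=\delta(q,t,\epsilon)>0$ such that, for every sufficiently large $n$, there is a code $C\le\F_q^n$ containing the all-one word with
\[
 d^\perp(C)\ge\delta n\qquad\text{and}\qquad\dim C^{*t}\le\epsilon n.
\]
\end{theorem}

We take traces of sections of a line bundle at the supersingular points of a moduli space of quaternionic shtukas with many legs. The use of supersingular points goes back to \cite{Ihara,TVZ} for curves; see \cite{Papikian,Maeda} for higher dimensions. Our points lie on many curves at once, and this keeps the Schur powers small. The main difficulty is the dual distance, since a subvariety of small degree through many of the points would carry a short dependency. We exclude such subvarieties by means of the partial Frobenius maps. The constants $\delta$ that we obtain are very small, and we do not estimate them.

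\section{Preliminaries}

\subsection{Linear codes and Schur powers}

For subspaces $A,A'$ of a coordinate space, $A*A'$ is the span of the coordinatewise products $aa'$ with $a\in A$ and $a'\in A'$. The all-one word is denoted by $\one$. If $\one\in C$, then $C\le C^{*2}\le C^{*3}\le\cdots$.

For a set $J$ of coordinates, $C|_J$ is the projection of $C$ to $J$. We have $d^\perp(C)\ge w$ if and only if $C|_J=\F_q^J$ whenever $|J|<w$. Hence a lower bound on the dual distance passes to projections and to larger codes, and $\dim C\ge d^\perp(C)-1$.

\begin{lemma}\label{lem:distance}
Let $C\ne0$ be $p$-divisible, and $4$-divisible if $q=2$. Then the minimum distance of $C$ is at least $d^\perp(C)$.
\end{lemma}

\begin{proof}
If $q=2$, then $C\le C^\perp$. Let $q>2$ and $c,c'\in C$. As in \cite[Proposition 13]{Ward2001}, consider $\sum_i(c_i+Xc'_i)^{q-1}$. This polynomial has degree less than $q$ and vanishes on $\F_q$, so it is zero. Its linear coefficient gives $\sum_ic_i^{q-2}c'_i=0$. Thus $c^{q-2}$ lies in $C^\perp$, and it has the same weight as $c$.
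\end{proof}

\begin{lemma}[{\cite{Olson}}]\label{lem:olson}
Let $n_1,\ldots,n_g$ be powers of $p$. Every sequence of more than $\sum_i(n_i-1)$ elements of $\bigoplus_i\Z/n_i\Z$ has a nonempty subsequence with sum zero.
\end{lemma}

\subsection{Hilbert functions}\label{sec:hilbert}

Put $\kk=\overline{\F}_q$. In this subsection and in Section \ref{sec:periodic}, $Y$ is a smooth projective $\kk$-scheme of pure dimension $r\ge2$. We fix a line bundle $L$ that is the pullback of a very ample line bundle under a finite \'etale map, and we assume that $L\otimes\omega_Y^{-1}$ is ample. Subvarieties are closed and irreducible, and degrees are taken with respect to $L$.

For a closed set $E\subseteq Y$ and $s\ge1$, let $I_s(E)$ be the space of sections of $L^s$ vanishing on $E$. Let $B_s(E)$ be their common zero set, and put
\[
 h_E(s)=\dim H^0(Y,L^s)/I_s(E).
\]
Then $E\subseteq B_{s+1}(E)\subseteq B_s(E)$ and $h_{B_s(E)}(s)=h_E(s)$. A finite set $E$ is \textit{$s$-independent} if $h_E(s)=|E|$.

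The next lemma is a multi-point form of an argument of Musta\c t\u a and Schwede \cite{MS}.

\begin{lemma}\label{lem:seshadri}
Let $E\subseteq Y$ be finite. If $\sum_{P\in E}\mult_PW\le s\deg W$ for every irreducible curve $W\subseteq Y$, then $E$ is $(r+1)s$-independent.
\end{lemma}

\begin{proof}
Let $\beta$ be the blow-up of $E$, with exceptional divisor $R$, and put $M=L^{(r+1)s}\otimes\omega_Y^{-1}$. By hypothesis, $s\beta^*L-R$ is nef. For small rational $\eta>0$, the last summand in
\[
 \beta^*M-rR=(r-\eta)(s\beta^*L-R)+\eta s\beta^*L+\bigl(\beta^*(L^s\otimes\omega_Y^{-1})-\eta R\bigr)
\]
is ample. Hence $\beta^*M-rR$ is ample.

Let $\mathcal I$ be the ideal sheaf of $E$, and let $Q$ be a large power of $p$. Serre vanishing on the blow-up gives $H^1(Y,\omega_Y\otimes M^Q\otimes\mathcal I^{rQ})=0$. The ideal $\mathcal I^{[Q]}$ generated by $Q$-th powers contains $\mathcal I^{rQ}$. Therefore global sections of $\omega_Y\otimes M^Q$ can be prescribed arbitrarily modulo $\mathcal I^{[Q]}$. If $F$ is the absolute $Q$-Frobenius of $Y$, the Cartier operator gives a surjection
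\[
 F_*(\omega_Y\otimes M^Q)\longrightarrow\omega_Y\otimes M=L^{(r+1)s},
\]
which sends multiples of $\mathcal I^{[Q]}$ to multiples of $\mathcal I$. So global sections of $L^{(r+1)s}$ can be prescribed arbitrarily modulo $\mathcal I$.
\end{proof}

The following estimates are of a standard type; compare \cite{CP}. We need constants that depend only on $r$.

\begin{lemma}\label{lem:hilbert}
The following statements hold.
\begin{enumerate}
\item If $V$ is a subvariety of dimension $a$, then $h_V(s)\le s^a\deg V+a$.
\item If $V_1,\ldots,V_u$ are distinct irreducible components of $B_s(E)$, all of dimension $a$, then
\[
 h_{V_1\cup\cdots\cup V_u}\bigl((r+1)s\bigr)\ge s^a\sum_i\deg V_i.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sections of $L^s$ map $V$ finitely onto a variety of degree at most $s^a\deg V$ spanning a projective space of dimension $h_V(s)-1$. The degree of such a variety exceeds its codimension. This proves (1).

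For (2), cut $\bigcup V_i$ by the pullbacks of $a$ general hypersurfaces of degree $s$. The map defining $L$ is \'etale, so Bertini's theorem gives a set $E'$ of exactly $s^a\sum\deg V_i$ points, each on only one component of $B_s(E)$. They are isolated common zeros of $I_s(E)$ and these $a$ sections. Thus, for every irreducible curve $W$ meeting $E'$, some section of $L^s$ vanishes on $E'$ but not on $W$. It follows that $\sum_{P\in E'}\mult_PW\le s\deg W$, and Lemma \ref{lem:seshadri} applies to $E'$.
\end{proof}

\section{Criteria for divisibility and independence}

This section contains two general criteria. The first obtains divisibility from a small Schur power. The second obtains a large dual distance from a symmetry of the evaluation points.

\subsection{Divisible projections}

\begin{proposition}\label{prop:divisible}
Let $n$ be a power of $p$ and let $\one\in C\le\F_q^{2n-1}$. If
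\[
 efp^e\dim C^{*(q-1)p^{e-1}}<n,
\]
then $C|_J$ is $p^e$-divisible for some set $J$ of $n$ coordinates.
\end{proposition}

\begin{proof}
Put $g=ef\dim C^{*(q-1)p^{e-1}}$. Consider the Witt vectors $(w_0,\ldots,w_{e-1})$ over the ring $\F_q^{2n-1}$ with $w_i\in C^{*(q-1)p^i}$ for all $i$. The $i$-th Witt addition polynomial is homogeneous of weight $p^i$ when the $j$-th components have weight $p^j$. Hence these vectors form a subgroup of
\[
 W_e(\F_q^{2n-1})=W_e(\F_q)^{2n-1},
\]
of order at most $p^g$. For $c\in C$, the subgroup contains $(c^{q-1},0,\ldots,0)$. This is the indicator vector of the support of $c$, with entries in $\Z/p^e\Z\subseteq W_e(\F_q)$.

The group generated by all these indicator vectors therefore has $g$ generators $y_1,\ldots,y_g\in(\Z/p^e\Z)^{2n-1}$. Attach to the $i$-th coordinate the element
\[
 (y_{1,i},\ldots,y_{g,i},1)\in(\Z/p^e\Z)^g\oplus\Z/n\Z.
\]
Since $g(p^e-1)+n-1<2n-1$, Lemma \ref{lem:olson} gives a nonempty set $J$ on which these elements sum to zero. The last entry forces $|J|=n$. The other entries show that every codeword has weight divisible by $p^e$ on $J$.
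\end{proof}

\subsection{An independence criterion using periodic subvarieties}\label{sec:periodic}

Let $\Phi:Y\to Y$ be a homeomorphism. A subvariety $V$ is \textit{periodic} if $\Phi^i(V)=V$ for some $i\ge1$. The proof below finds a range of degrees in which a base locus keeps its dimension, and then counts the translates of a component. This scheme is borrowed from the zero estimates of transcendence theory \cite{Philippon}.

\begin{theorem}\label{thm:criterion}
Let $S\subseteq Y$ be a finite set of fixed points of $\Phi$, and let $\Lambda,N$ be positive integers. Suppose that
\begin{enumerate}
\item $\Phi^{\pm1}(B_{\Lambda s}(E))\subseteq B_s(E)$ for all $E\subseteq S$ and $s\ge1$;
\item every periodic subvariety of positive dimension that meets $S$ has degree at least $N$.
\end{enumerate}
Put
\begin{equation}\label{eq:s0}
 u=(r+1)^r+r+1,\qquad s_0=(r+1)^{r+1}\Lambda^{2ur}.
\end{equation}
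Then every set $E\subseteq S$ with $|E|<N$ is $s_0$-independent.
\end{theorem}

\begin{proof}
Put $\Theta=(r+1)\Lambda^{2u}$, so that $s_0=(r+1)\Theta^r$. Suppose that $E$ is not $s_0$-independent. By Lemma \ref{lem:seshadri}, some irreducible curve $W$ satisfies
\[
 \sum_{P\in E}\mult_PW>\Theta^r\deg W.
\]
Replace $E$ by the nonempty set $E\cap W$, and write $B_s=B_s(E)$. Then $W\subseteq B_s$ for $s\le\Theta^r$. For such $s$, let $a(s)$ be the largest dimension of a subvariety of $B_s$ containing $W$. Since
\[
 r\ge a(1)\ge a(\Theta)\ge\cdots\ge a(\Theta^r)\ge1,
\]
there is $s\le\Theta^{r-1}$ with $a(s)=a(\Theta s)=:a$. Choose $V$ of dimension $a$ with $W\subseteq V\subseteq B_{\Theta s}$. It is an irreducible component of $B_s$.

Put $s'=\Lambda^us$ and $V_i=\Phi^i(V)$ for $0\le i<u$. By (1),
\begin{equation}\label{eq:sandwich}
 E\subseteq V_i\subseteq B_{(r+1)s'}\subseteq B_{s'}.
\end{equation}
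Each $V_i$ is a component of $B_{s'}$. Indeed, $\Phi^{-i}$ would carry a larger subvariety of $B_{s'}$ to a subvariety of $B_s$ properly containing $V$.

Suppose that the $V_i$ are distinct, and let $d$ be their least degree. By \eqref{eq:sandwich} and both parts of Lemma \ref{lem:hilbert},
\[
 u(s')^ad\le h_{\bigcup V_i}\bigl((r+1)s'\bigr)=h_E\bigl((r+1)s'\bigr)\le(r+1)^a(s')^ad+a.
\]
This contradicts the choice of $u$. Hence $V$ is periodic. Applying (2), and then Lemma \ref{lem:hilbert}(2) to $V$ alone, we obtain
\[
 N\le\deg V\le h_V\bigl((r+1)s'\bigr)=h_E\bigl((r+1)s'\bigr)\le|E|,
\]
a contradiction.
\end{proof}

The next example explains why products of curves cannot be used.

\begin{example}
Let $X$ be a curve over $\F_q$, let $Y=X\times X$ and $S=Y(\F_q)$, and let $L$ be the external square of a line bundle over $\F_q$. The Frobenius map satisfies (1) with $\Lambda=1$, but the fibres through the points of $S$ are periodic. The evaluation codes have the form $A\otimes A$. Unless $A$ is the whole space, their dual distance is $d^\perp(A)\le|S|^{1/2}$.
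\end{example}

\section{Quaternionic shtukas and their supersingular points}\label{sec:shtukas}

We now construct varieties to which Theorem \ref{thm:criterion} applies with $N$ proportional to $|S|$. Fix an even integer $r\ge2$.

\subsection{The moduli spaces}\label{sec:moduli}

The constructions in this subsection are standard; see \cite{Drinfeld}, \cite[Chapter I]{Lafforgue} and \cite[Section 1]{Lau2004}. All choices made here depend only on $q$ and $r$.

Let $K=\F_q(z)$, let $D$ be a quaternion algebra over $K$ ramified at more than $r$ places, and let $\cD$ be a sheaf of maximal orders of $D$ on $\PP^1$. Fix a nonconstant $\mathfrak n\in\F_q[z]$ prime to the ramified places. Let $\cB\subseteq\mathbb A^r$ be the affine open set of tuples $x=(x_1,\ldots,x_r)$ of distinct points avoiding $\mathfrak n$ and the ramified places.

For an $\F_q$-scheme $R$, write ${}^\tau(-)$ for pullback by $\mathrm{id}\times\mathrm{Frob}_q$ on $\PP^1\times R$. An inclusion of $\cD\boxtimes\cO_R$-modules is \textit{elementary at $x_j$} if its cokernel is a vector bundle of rank two on the graph of $x_j$. A \textit{shtuka} over $R$ with \textit{legs} $x\in\cB(R)$ consists of
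\begin{itemize}
\item a locally free right $\cD\boxtimes\cO_R$-module $\cE$ of rank one;
\item an isomorphism $\varphi:{}^\tau\cE\to\cE$ away from the legs such that, near $x_j$, the map $\varphi$ (for odd $j$) or $\varphi^{-1}$ (for even $j$) is an elementary inclusion;
\item a trivialization of $\cE$ modulo $\mathfrak n$ compatible with $\varphi$.
\end{itemize}
We identify $\cE$ with its twist $\cE(\infty)$.

\begin{theorem}[{\cite[Sections 1.3 and 1.4]{Lau2004}, \cite[Theorem A]{Lau2007}}]
If $\deg\mathfrak n$ is sufficiently large, shtukas are classified by a scheme $\cY$ that is smooth and projective of relative dimension $r$ over $\cB$.
\end{theorem}

In our case, Lau's criterion for properness says exactly that more than $r$ places ramify; see also \cite[Theorem 1.1]{CKP}. Fix such an $\mathfrak n$. Call a finite place \textit{admissible} if $D$ splits there and its monic irreducible polynomial is $1$ modulo $\mathfrak n$. The number of admissible places of degree $\mu$ tends to infinity with $\mu$ \cite[Theorem 4.8]{Rosen}.

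Fix an admissible place $v$, with polynomial $\pi_v$, completion $K_v\supset\cO_v$ and residue field of order $q_v$. Shrink $\cB$ so that the legs avoid $v$. The $\varphi$-compatible trivializations of the completion of $\cE$ at $v$ form a profinite \'etale $\GL_2(\cO_v)$-torsor over $\cY$. The group $\GL_2(K_v)$ acts on it by changing the lattice at $v$. The scalar $\pi_v$ acts trivially, because $\pi_v\equiv1\pmod{\mathfrak n}$ and twists at $\infty$ are identified. Dividing by $\cO_v^\times$ gives a $\PGL_2(\cO_v)$-torsor $\cY_\infty\to\cY$ with an action of
\[
 G=\PGL_2(K_v).
\]
Put $\cY_0=\cY$. For $\ell\ge1$, let $\cY_\ell\to\cY$ be the associated finite \'etale cover with fibre $\PP^1(\cO_v/\pi_v^\ell)$. Its degree is $N_\ell=(q_v+1)q_v^{\ell-1}$.

The \textit{partial Frobenius} $F_j$ replaces $\cE$ by ${}^\tau\cE$ near $x_j$, glued by $\varphi$, and changes nothing elsewhere. It moves the $j$-th leg to $x_j^q$. It is a morphism on each $\cY_\ell$ over the open set where $x_i\ne x_{i'}^q$ for all $i\ne i'$. Where the composites are defined, the $F_j$ commute and $F_1\cdots F_r$ is the $q$-Frobenius $\Fr$.

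Choose a very ample line bundle $L$ on $\cY$ such that $L\otimes\omega_{\cY/\cB}^{-1}$ is ample. Choose an integer $\kappa\ge2$ such that
\begin{equation}\label{eq:kappa}
 L^\kappa\otimes F_j^*L^{-1}\text{ is globally generated on the domain of }F_j\quad(1\le j\le r).
\end{equation}
We also write $L$ for its pullback to $\cY_\ell$. Then \eqref{eq:kappa} holds there with the same $\kappa$.

\subsection{The supersingular divisors}\label{sec:ss}

Let $o_1,\ldots,o_r\ne v$ be distinct admissible places, with polynomials $\pi_j$ of degrees $\mu_j\ge2$. Put
\[
 Q_j=q^{\mu_j},\qquad m_j=2\mu_j.
\]
Choose a root $x_j\in\kk$ of each $\pi_j$, and let $Y_\ell$ be the fibre of $\cY_\ell$ at $x$. Fix a finite $\ell$ and write $Y=Y_\ell$. The pair $(Y,L)$ is as in Section \ref{sec:hilbert}. All composites of the $F_j$ are defined on $Y$, and they are homeomorphisms onto fibres of $\cY_\ell$. In particular, $\Psi_j=F_j^{m_j}$ is an endomorphism of $Y$.

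Since $D$ splits at $o_j$, the completion of $\cE$ along $x_j$ is $M_j\oplus M_j$, with $M_j$ locally free of rank two over $\cO_Y[[\pi_j]]$. Of the $\mu_j$ factors of the iterate $\varphi^{\mu_j}$, exactly one fails to be an isomorphism at $x_j$. Put $\phi_j=\varphi^{\mu_j}$ for odd $j$ and $\phi_j=\pi_j\varphi^{\mu_j}$ for even $j$. In both cases we obtain an injection
\[
 \phi_j:M_j^{(Q_j)}\longrightarrow M_j
\]
whose cokernel is a line bundle on $Y$. Here $(Q_j)$ denotes pullback by the $Q_j$-Frobenius of $Y$. Let $\lambda_j$ and $\lambda'_j$ be the image and the kernel of $\phi_j$ modulo $\pi_j$. Both are line bundles. Define $Z_j$ to be the zero scheme of the induced map $\lambda_j^{(Q_j)}\to\lambda_j$, which is a section of $\lambda_j^{1-Q_j}$. Equivalently, $Z_j$ is the locus where $\lambda'_j=\lambda_j^{(Q_j)}$.

At a $\kk$-point, we view $\phi_j$ as a semilinear endomorphism of $M_j$. The point lies on $Z_j$ exactly when $\phi_j^2$ vanishes modulo $\pi_j$. Comparing colengths, this means that
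\begin{equation}\label{eq:ss}
 \phi_j^2M_j=\pi_jM_j.
\end{equation}
The $Z_j$ are analogues of the Goren--Oort divisors on Hilbert modular varieties \cite{GO}. Put
\[
 S=\bigcap_{i=1}^rZ_i,\qquad X_j=\bigcap_{i\ne j}Z_i.
\]
All these schemes are pulled back from $Y_0$. We write $S_0$ for the set $S$ at level zero.

\begin{lemma}\label{lem:strata}
After enlarging $\kappa$ by an amount independent of $x$ and $\ell$, the following statements hold.
\begin{enumerate}
\item The $Z_j$ are smooth divisors with normal crossings. In particular, $X_j$ is a smooth curve and $S$ is finite and reduced.
\item The set $S$ is nonempty.
\item The map $\Psi_j$ fixes every point of $S$. Moreover, $\Psi_j^*Z_j=q^{m_j}Z_j$, and $\Psi_j^*Z_i=Z_i$ for $i\ne j$.
\item We have $\deg X_j\le\kappa|S|/(Q_j-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), consider a first-order deformation $\cE'$ of a point $\cE$ of $Y$. Frobenius kills the square-zero ideal, so ${}^\tau\cE'$ is the constant deformation of ${}^\tau\cE$. The module $\cE'$ is recovered from it by elementary modifications at the legs, and the $j$-th modification is determined by the line $\lambda'_j$. Conversely, any deformations of these $r$ lines define a deformation of the shtuka. The tangent space of $Y$ is therefore $\bigoplus_jT_{\lambda'_j}\PP^1$. Since $\lambda_j^{(Q_j)}$ is constant to first order, the tangent space of $Z_j$ is the $j$-th coordinate hyperplane.

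For (2), choose a separable quadratic extension $K'/K$ ramified at every $o_j$ and at every ramified place of $D$. Then $K'$ embeds in $D$, and its curve is geometrically connected. Let $\cO'$ be the normalization of $\cO_{\PP^1}$ in $K'$, and let $x'_j$ be the point above $x_j$. The divisor $\sum(-1)^jx'_j$ has degree zero. Lang's theorem for the Jacobian gives a line bundle $\cM$ over $\kk$ with
\[
 {}^\tau\cM\cong\cM\Bigl(\sum_j(-1)^jx'_j\Bigr).
\]
As $\cD$ is maximal, the lattice $\cO'\cD\subset D$ is locally free of rank one over $\cD$. Hence $\cE=\cM\otimes_{\cO'}\cO'\cD$ is a shtuka; its level structures exist by Lang's theorem. At $x'_j$, the map $\varphi^{\mu_j}$ multiplies the completed stalk of $\cM$ by a uniformizer for odd $j$, and by its inverse for even $j$. Since $\pi_j$ has order two at $x'_j$, equation \eqref{eq:ss} holds for all $j$.

For (3), note that $F_j^n\cE$ agrees with $\cE$ away from $o_j$, and with ${}^{\tau^n}\cE$ above $o_j$, through $\varphi^n$. Thus $\Psi_j$ replaces $(M_j,\phi_j)$ by its $q^{m_j}$-Frobenius pullback and preserves the other $(M_i,\phi_i)$. This gives the formulas for $\Psi_j^*Z_i$. At a point of $S$, equation \eqref{eq:ss}, transported by $\varphi$ to the conjugates of $x_j$, gives $\Psi_j\cE=\cE((-1)^jo_j)$. Multiplication by $\pi_j^{\pm1}$ identifies this with a twist of $\cE$ at $\infty$. It is the identity modulo $\mathfrak n$ and a unit scalar at $v$. So the point is fixed.

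For (4), it suffices to take $\ell=0$. By (1),
\[
 |S|=(\lambda_1^{-1}\cdots\lambda_r^{-1})\prod_i(Q_i-1),\qquad
 \deg X_j=\Bigl(L\cdot\prod_{i\ne j}\lambda_i^{-1}\Bigr)\prod_{i\ne j}(Q_i-1),
\]
where the first factors are intersection numbers. By (2), the one in the formula for $|S|$ is at least $1$. The bundle $\lambda_i\oplus\lambda_i$ is the image of $\varphi$, or of $(z-x_i)\varphi$ for even $i$, in the restriction of $\cE$ to the graph of $x_i$. This image is a vector bundle on all of $\cY$. Hence $\lambda_i^2$ is the restriction of a line bundle on $\cY$ that does not depend on $x$. Since $\cY$ is flat and projective over the connected base $\cB$, the intersection numbers do not depend on $x$.
\end{proof}

\subsection{Independence of the supersingular points}

We use the following special case of a theorem on closed subgroups of finite covolume.

\begin{theorem}[{\cite{Prasad}, \cite[Chapter II, Theorem 5.1]{Margulis}}]\label{thm:prasad}
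A closed nondiscrete subgroup of $\PGL_2(K_v)$ that contains a cocompact lattice contains the image of $\SL_2(K_v)$.
\end{theorem}

\begin{lemma}\label{lem:connected}
Let $X\subset Y_0$ be a component of $X_j$ that meets $S_0$. Then the preimage of $X$ in $Y_\ell$ is connected for every finite $\ell$.
\end{lemma}

\begin{proof}
The action of $G$ on $Y_\infty$ does not change $(M_i,\phi_i)$, so it preserves the preimages of the $Z_i$. Choose $P\in Y_\infty$ above $X\cap S_0$. Let $\widetilde X$ be the connected component through $P$ of the preimage of $X_j$, and let $H\le G$ be its stabilizer. The group $H\cap\PGL_2(\cO_v)$ is the Galois group of $\widetilde X\to X$. It is compact, and $\PGL_2(\cO_v)$ is open, so $H$ is closed.

The stabilizer $\Gamma$ of $P$ lies in $H$. It meets $\PGL_2(\cO_v)$ trivially, so it is discrete. The orbit of $P$ lies above the finite set $S_0$, so it is a finite union of $\PGL_2(\cO_v)$-orbits. Thus $\Gamma$ is a cocompact lattice.

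Suppose that $H$ is discrete. Then $\widetilde X\to X$ is finite, and $\widetilde X$ is a smooth projective curve. The number $|X\cap S_0|=X\cdot Z_j$ is a positive multiple of $Q_j-1\ge3$. So $\Gamma$ acts on $\widetilde X$ preserving a finite set of at least three points. It follows that a subgroup $\Gamma'$ of finite index acts trivially.

Choose a point of $\widetilde X$ that is not above $Z_j$. Its stabilizer in $G$ lies in the image of the group of automorphisms of the generic fibre of $\cE$ that commute with $D$ and $\varphi$. This group acts faithfully on $M_j[1/\pi_j]$ and preserves the subspace $\{y:\phi_j^ny\to0\}$. Off $Z_j$, every positive power of $\phi_j$ has rank one modulo $\pi_j$. By the Fitting decomposition, the subspace is a line. Hence $\Gamma'$ is solvable. This is impossible for a lattice in the nonamenable group $G$.

Therefore $H$ is nondiscrete. By Theorem \ref{thm:prasad}, the Galois group of $\widetilde X\to X$ contains the image of $\SL_2(\cO_v)$, which is transitive on $\PP^1(\cO_v/\pi_v^\ell)$.
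\end{proof}

\begin{proposition}\label{prop:independent}
Let $\ell\ge1$, and let $n_1,\ldots,n_r$ be pairwise distinct positive integers with $m_j\mid n_j$. Put $n_+=\max n_j$, $n_-=\min n_j$ and
\[
 \Lambda=\kappa^{r(n_+-n_-)}.
\]
With $s_0$ as in \eqref{eq:s0}, every set of fewer than $N_\ell$ points of $S$ is $s_0$-independent.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:strata}(3), $\Phi=\prod_jF_j^{n_j}$ fixes $S$ pointwise, and $\Phi^*Z_j=q^{n_j}Z_j$. We verify the two hypotheses of Theorem \ref{thm:criterion}.

Let $E$ be a finite subset of a fibre of $\cY_\ell$ on which the $F_j$ are defined. Pulling back sections and using \eqref{eq:kappa} gives
\[
 F_j(B_{\kappa s}(E))\subseteq B_s(F_jE).
\]
On $\kk$-points, $\Fr$ is Galois conjugation. Since $\cY_\ell$ and $L$ are defined over $\F_q$, we have $\Fr(B_s(E))=B_s(\Fr E)$, with no loss in $s$. On points,
\[
 \Phi=\Fr^{n_-}\prod_jF_j^{n_j-n_-},\qquad
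 \Phi^{-1}=\Fr^{-n_+}\prod_jF_j^{n_+-n_j}.
\]
The first hypothesis follows.

Now let $V$ be a periodic subvariety of positive dimension through $P\in S$. The set $I=\{j:V\not\subseteq Z_j\}$ is nonempty. Let $V'$ be the component through $P$ of the smooth scheme $\bigcap_{j\notin I}Z_j$. Then $V\subseteq V'$, and we claim that equality holds.

Take local equations $z_j$ of the $Z_j$ at $P$, so that $\widehat\cO_{V',P}=\kk[[z_j:j\in I]]$. If $V\ne V'$, a nonzero series $g$ in this ring vanishes on $V$. Choose a formal arc in $V$, centred at $P$, on which each $z_j$ with $j\in I$ has finite order $w_j$. For a multiple $i$ of the period of $V$, its image under $\Phi^i$ is an arc in $V$ on which $z_j$ has order $w_jq^{in_j}$.

Order the variables by decreasing $n_j$, and let $z^\alpha$ be the lexicographically least monomial of $g$. Suppose that another monomial of $g$ first differs from it at $z_j$. On the new arc, its order exceeds that of $z^\alpha$ by at least
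\[
 w_jq^{in_j}-\sum_{j'\in I,\ n_{j'}<n_j}\alpha_{j'}w_{j'}q^{in_{j'}}.
\]
For large $i$ this is positive for every $j\in I$. Then $g$ does not vanish on the arc, a contradiction. Hence $V=V'$.

For $j\in I$, it follows that $V$ contains the component of $X_j$ through $P$. By Lemma \ref{lem:connected}, $V$ contains a whole fibre of $Y\to Y_0$. As a connected component of $\bigcap_{j\notin I}Z_j$, it is finite \'etale over its image in $Y_0$. This map has degree $N_\ell$, so $\deg V\ge N_\ell$.
\end{proof}

\subsection{Products of conjugate codes}

For $A\le\kk^S$ and $i\ge0$, let $A^{[i]}$ be obtained by raising all coordinates to the power $q^i$. Products of such conjugates govern descent to a subfield, as in \cite{Rand2013}. Write $\|\theta\|$ for the distance from a real number $\theta$ to the nearest integer.

\begin{proposition}\label{prop:products}
Let $A\le\kk^S$ be obtained by evaluating $H^0(Y,L^s)$ on $S$, using any trivializations. Let $t\ge1$ and $t'\le t$, and let $i_1,\ldots,i_{t'}\ge0$. Suppose that, for some $j$, we have $\|i_h/m_j\|\le1/8$ for all $h$. Then
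\[
 \dim\bigl(A^{[i_1]}*\cdots*A^{[i_{t'}]}\bigr)\le4\kappa st\,q^{-m_j/4}|S|.
\]
The empty product is understood to be $\kk\one$.
\end{proposition}

\begin{proof}
Adding the same integer to all $i_h$ does not change the dimension. We may therefore assume that their residues modulo $m_j$ lie in $[0,m_j/4]$.

Let $X$ be a component of $X_j$ that meets $S$. Say that a subspace of $\kk^{S\cap X}$ has \textit{degree at most $b$} if it is contained in an evaluation code of a line bundle of degree at most $b$ on $X$. For $b\ge0$, its dimension is then at most $b+1$. Degrees add under Schur products, and the operation $[1]$ multiplies them by at most $q$.

The operation $[m_j]$, however, does not increase the degree. Indeed, by Lemma \ref{lem:strata}(3), $\Psi_j$ maps $X$ bijectively to itself, with ramification index $q^{m_j}$ at the points of $S\cap X$. It is thus the $q^{m_j}$-Frobenius followed by an isomorphism from the conjugate curve to $X$. This isomorphism sends the conjugate of each $P\in S\cap X$ to $P$. It therefore identifies the conjugate of an evaluation code with an evaluation code of the same degree.

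Consequently, the restriction of the product to $S\cap X$ has degree at most $stq^{m_j/4}\deg X$, and dimension at most twice that number. Summing over $X$ and using Lemma \ref{lem:strata}(4), we bound the dimension of the product by
\[
 2stq^{m_j/4}\,\frac{\kappa|S|}{q^{m_j/2}-1}\le4\kappa st\,q^{-m_j/4}|S|.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:schur}}

It remains to choose the $m_j$. Proposition \ref{prop:products} requires every tuple of exponents to be small modulo some $m_j$. Proposition \ref{prop:independent} requires distinct multiples of the $m_j$ that are close together. The following form of Dirichlet's box principle lets us arrange both.

\begin{lemma}\label{lem:box}
For every $t\ge1$, there are an even $r\ge2$ and positive integers $a_j\le b_j$ $(1\le j\le r)$, with the $b_j$ pairwise distinct, having the following property. For every integer $U\ge1$ and all real $\theta_1,\ldots,\theta_t$, there is $j$ such that
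\[
 \|a_j(U+b_j)\theta_h\|\le1/8\qquad(1\le h\le t).
\]
\end{lemma}

\begin{proof}
Let $j$ run over the pairs $\alpha<\beta$ in $\{2^i:0\le i\le8^t\}$, and put $a_j=\beta-\alpha$ and $b_j=\beta+\alpha$. Then $r=\binom{8^t+1}2$ is even, the $b_j$ are distinct, and
\[
 a_j(U+b_j)=(\beta U+\beta^2)-(\alpha U+\alpha^2).
\]
Divide $(\mathbb R/\Z)^t$ into $8^t$ boxes of side $1/8$. Two of the $8^t+1$ points $(\alpha U+\alpha^2)(\theta_1,\ldots,\theta_t)$ lie in the same box.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schur}]
Take $r,a_j,b_j$ from Lemma \ref{lem:box}, and put $b=\max b_j$. Section \ref{sec:shtukas} provides $\kappa$ and $q_v$, and \eqref{eq:s0} defines $u$. These depend only on $q$ and $r$. Fix an integer $U\ge b$ with
\[
 \kappa^{4ur^2b^2/U}\le q^{1/8}.
\]
Let $T$ be a large multiple of $2\prod_ja_j(U+b_j)$, and put
\[
 m_j=\frac T{a_j(U+b_j)},\qquad n_j=\frac T{U+b_j},\qquad m=\frac T{2bU}.
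\]
The $m_j$ are even and at least $m$. The $n_j=a_jm_j$ are pairwise distinct, and
\[
 n_+-n_-\le\frac{bT}{U^2}=\frac{2b^2m}U.
\]
Hence the integer $s_0$ in Proposition \ref{prop:independent} satisfies
\begin{equation}\label{eq:small}
 s_0\le(r+1)^{r+1}q^{m/8}.
\end{equation}

Since $T$ is large, there are distinct admissible places $o_j\ne v$ of degrees $m_j/2\ge2$. Form $Y=Y_\ell$ and $S$ as in Section \ref{sec:ss}, with $\ell\ge1$. Then $|S|=N_\ell|S_0|$. The legs lie in $\F_{q^T}$, so $Y$ and $L$ are defined over this field. The points of $S$ are rational over it, because $\Fr^T=\prod_j\Psi_j^{T/m_j}$ fixes them. Evaluating the sections of $L^{s_0}$ on $S$ thus gives a code $A_0\le\F_{q^T}^S$. Put $A=A_0\otimes\kk$ and
\[
 C_0=\F_q\one+\Tr_{\F_{q^T}/\F_q}(A_0)\le\F_q^S.
\]
By Proposition \ref{prop:independent}, the projection of $A_0$ to any set of fewer than $N_\ell$ coordinates is onto. The trace is surjective, so the same is true of $C_0$. Thus
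\begin{equation}\label{eq:dual}
 d^\perp(C_0)\ge N_\ell=|S|/|S_0|.
\end{equation}

The code $C_0$ lies in $\kk\one+\sum_{0\le i<T}A^{[i]}$. Hence $C_0^{*t}$ lies in a sum of $(T+1)^t$ products $A^{[i_1]}*\cdots*A^{[i_{t'}]}$ with $t'\le t$. Lemma \ref{lem:box}, with $\theta_h=i_h/T$, shows that Proposition \ref{prop:products} applies to each of them. By \eqref{eq:small},
\[
 \frac{\dim C_0^{*t}}{|S|}\le4\kappa t(r+1)^{r+1}(T+1)^tq^{-T/(16bU)}.
\]
Fix $T$ so large that the right side is at most $\epsilon/q_v$, and fix the legs. Put $\delta=1/|S_0|$. None of these choices depends on $\ell$.

For every sufficiently large $n$, there is $\ell\ge1$ with $n\le|S|<q_vn$. Let $C$ be the projection of $C_0$ to any $n$ coordinates. Then $\one\in C$ and $\dim C^{*t}\le\epsilon n$, and \eqref{eq:dual} gives $d^\perp(C)\ge\delta n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $e\ge2$. Let $n$ be a large power of $p$. Apply Theorem \ref{thm:schur} with length $2n-1$, with $t(q-1)p^{e-1}$ in place of $t$, and with $\epsilon=1/(2efp^e)$. We obtain a code $C_1\ni\one$ with $d^\perp(C_1)\ge\delta_1n$, where $\delta_1>0$ does not depend on $n$.

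The code $C_1^{*t}$ satisfies the hypothesis of Proposition \ref{prop:divisible}. Let $J$ be the resulting set of $n$ coordinates, and put $C=C_1|_J$. Then $C^{*t}$ is $p^e$-divisible and has dimension less than $n/2$. For $1\le i\le t$, we have $C\le C^{*i}\le C^{*t}$. Hence $C^{*i}$ is $p^e$-divisible and has dual distance at least $\delta_1n$. Its dimension is at least $\delta_1n-1$, and its minimum distance is at least $\delta_1n$ by Lemma \ref{lem:distance}. The theorem follows with $\delta=\delta_1/2$.
\end{proof}

\end{document}
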